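\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\OO{{\mathcal O}}
\newcommand\cA{{\mathcal A}}
\newcommand\cK{{\mathcal K}}
\newcommand\cT{{\mathcal T}}
\newcommand\tB{{\widetilde B}}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\tr{tr}
\newcommand\pr{{\mathrm{pr}}}

\begin{document}

\title[K-equivalence without derived equivalence]
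      {K-equivalent orbifolds\\ that are not derived equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Counting short orthogonal vectors in the Euler forms of toric
orbifolds with an involution disproves Kawamata's conjecture that
K-equivalent orbifolds are derived equivalent.  The counterexamples
are projective and occur in every dimension at least seven.  The same
obstruction separates K-equivalent smooth complete nonprojective
varieties in every dimension at least five.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection*{Background and motivation}

Two birational varieties are \emph{K-equivalent} if their canonical
divisors agree on a common resolution.  Flops, crepant resolutions,
and birational maps between minimal models all produce K-equivalences.
The canonical divisor is visible in the derived category of coherent
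sheaves through the Serre functor, and Bondal and Orlov
\cite[Conjecture~4.4]{BO02} and Kawamata \cite[Conjecture~1.2]{Kaw02}
predicted that K-equivalent smooth projective varieties have
equivalent derived categories.  This prediction, together with a
companion for inequalities of canonical divisors, is known as the DK
conjecture.

The minimal model program does not stay among smooth varieties.
Kawamata therefore formulated the conjecture for varieties with
quotient singularities, taking sheaves on the associated smooth
Deligne--Mumford stacks \cite[Conjecture~2.2]{Kaw05}.  In that form it
includes the derived McKay correspondence.  The evidence includes
threefold flops \cite{Bri02}, the McKay correspondence in dimension
three \cite{BKR01}, toroidal flops and crepant divisorial contractions
\cite{Kaw05}, many wall crossings in geometric invariant theory
\cite{HL15,BFK19}, and hyperk\"ahler varieties of $K3^{[n]}$ and
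generalized Kummer type \cite{MSYZ25,DWZ26}.  N.~Zhang and S.~Zhang
recently disproved the inequality part of the conjecture \cite{ZZ26}.
The inequalities in their examples are strict, so the assertion about
K-equivalence was left open.

\subsection*{The conjecture and its counterexamples}

Kawamata's conjecture \cite[Conjecture~2.2]{Kaw05} is false, even for
projective varieties with no boundary divisor.  In every dimension at
least~$7$ there are K-equivalent projective varieties with abelian
quotient singularities whose stacks are not derived equivalent
(Corollary~\ref{c:projective}).  If completeness is asked for in place
of projectivity, then singularities are not needed: in every dimension
at least~$5$ there are K-equivalent smooth complete varieties that are
not derived equivalent (Corollary~\ref{c:smooth}).  The original case,
in which the varieties are both smooth and projective, is not settled
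here.  The examples show that neither of those two hypotheses can be
relaxed in the expected way.

Both constructions start from two toric orbifolds $X$ and~$X'$ whose
fans contain different triangulations of one nonconvex lattice
polyhedron.  The complete subvarieties of the open set defined by the
polyhedron support a lattice of classes in the Grothendieck group.  An
involution~$g$ preserves both triangulations, and the Euler form is
positive on the classes negated by~$g$.  Short vectors can therefore
be counted, and $X'$ has more mutually orthogonal ones than~$X$ does
(Sections~\ref{s:projective} and~\ref{s:smooth}).

A derived equivalence between $X$ and~$X'$ has no reason to respect
the involution.  The remedy is to make $g$ into monodromy, by forming
bundles with fibers $X$ and~$X'$ over a product of curves.
Theorem~\ref{t:isometry} extracts from any derived equivalence of the
bundles an isometry of the fibers that commutes with~$g$, along with
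enough control over supports to compare the two counts.

\subsection*{Flops vs.~K-equivalences}

The closest precedent is \cite{ZZ26}, whose obstructions also come
from Euler forms of objects confined to fibers.  Those obstructions
are congruences, whereas the one here comes from positivity.  The use
of the Picard variety to confine supports (Lemma~\ref{l:support}) is
as in \cite[Lemma~3.2]{ZZ26}, and the transport of connected group
actions across an equivalence (Proposition~\ref{p:rouquier}) is due to
Rouquier \cite{Rou11}.  The twisted polyhedron in
Section~\ref{s:smooth} is a relative of Sch\"onhardt's \cite{Sch28},
of Oda's nonprojective threefold \cite{Oda88}, and of the
noncollapsible cobordisms in Morelli's theory \cite{Mor96}.

Positive results for toric varieties proceed one flop at a time.  For
regular triangulations of a convex polytope this is justified by the
secondary fan \cite[Chapters~14--15]{CLS11}.  Orbifolds arise along
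the way even when both ends are smooth; see \cite{FS26}.  A general
K-equivalence, however, need not lie over a common crepant
contraction, and nonconvexity is how that shows up in the fans.

Kawamata \cite{Kaw16} states that every toric K-equivalence of
projective $\QQ$-factorial toric varieties that is an isomorphism in
codimension one factors into flops, and hence yields a derived
equivalence.  The varieties in Corollary~\ref{c:projective} are toric
bundles and not toric varieties, so they do not formally contradict
that statement.  One step of its proof does fail for their fibers, as
Remark~\ref{r:wall} explains.

\section{Orbifolds, fans, and Euler forms}\label{s:background}

This section fixes conventions and records the results needed from the
literature.  Everything is over~$\CC$.

\subsection{Toric orbifolds}

An \emph{orbifold} is the smooth Deligne--Mumford stack, with trivial
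stabilizers in codimension one, attached to a normal variety with
quotient singularities.  Smooth varieties are orbifolds.  The words
complete, projective, and K-equivalent refer to the underlying
varieties.  Write $D(X)$ for the bounded derived category of coherent
sheaves on the stack~$X$.  Equivalences are exact and $\CC$-linear.

A simplicial fan in a lattice~$N$ defines a toric orbifold~$X$ with
torus~$T$; the reference for toric geometry is \cite{CLS11}.  A
\emph{stratum} is an orbit closure.  When $X$ is complete, a stratum
lies in a $T$-stable open set as soon as its fixed points do.  A
stratum is \emph{K-trivial} if $K_X$ has degree~$0$ on every curve
in~it.

The \emph{canonical function} of the fan is linear on each cone and
equals~$1$ on the primitive generators of the rays.  It is linear
across a wall exactly when the corresponding curve is K-trivial.  A
maximal cone is \emph{Gorenstein} if the canonical function is
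integral on it, or equivalently if the stabilizer of its fixed point
acts trivially on the fiber of~$\omega_X$.  Complete fans with the
same canonical function define K-equivalent orbifolds.

\subsection{Gale duality}\label{sub:gale}

Let $\cA$ be a finite set of labels, each with a \emph{weight}
in~$\ZZ^3$.  Assume that the weights generate~$\ZZ^3$ and sum to~$0$.
Let $N$ be dual to the kernel of $\ZZ^\cA \to \ZZ^3$.  Each label
determines a vector in~$N$, on which $\kappa = (1,\dots,1)$ takes the
value~$1$.  These vectors span a cone~$\Gamma$.  The following
dictionary is from \cite[Chapters~14--15]{CLS11}.
\begin{enumerate}
\item
The facets of~$\Gamma$ are spanned by the complements of the minimal
sets of labels whose weights satisfy a positive linear relation.
\item
A generic $\theta \in \RR^3$ determines a simplicial subdivision
of~$\Gamma$ with a strictly convex support function.  Its maximal
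cones are spanned by the complements of the \emph{$\theta$-triples},
meaning the triples of labels whose weights span a cone
containing~$\theta$.
\item
The stabilizer of the fixed point of a $\theta$-triple~$I$ has
character group $\ZZ^3/\ZZ I$.  It acts on the tangent space by the
remaining weights.
\item
Strata correspond to the sets $J \subseteq \cA$ containing a
$\theta$-triple.  The stratum of~$J$ has dimension $|J|-3$ and is the
transverse intersection of the divisors $D_\ell$ for $\ell \notin J$.
It is complete exactly when the weights in~$J$ satisfy no nontrivial
relation with nonnegative coefficients.
\end{enumerate}
Fixed points and strata are named by these sets of labels.

\subsection{Riemann--Roch}

A \emph{sector} $(F,\gamma)$ is a component of the inertia stack.  For
a toric orbifold, $F$ is a stratum and $\gamma$ is an element of its
generic stabilizer with no nonzero fixed normal vector.  Let
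$\ch_\gamma$ be the sum of the Chern characters of the eigenbundles
of~$\gamma$ on~$F$, each multiplied by its eigenvalue.

\begin{thm}[{\cite{Kws79,Toe99}}]\label{t:RR}
The Euler form of a complete orbifold~$X$ is
$$
  \chi(\alpha,\beta) = \sum_{(F,\gamma)} \int_F
  \frac{\ch_\gamma(\alpha^\vee)\ch_\gamma(\beta)\td(F)}
       {\ch_\gamma(\lambda_{-1}N_F^\vee)}.
$$
\end{thm}

\begin{remark}\label{r:RR}
Three special cases are used repeatedly.
\begin{enumerate}
\item\label{i:zero}
A sector contributes~$0$ if the supports of $\alpha$ and~$\beta$ meet
$F$ in sets whose dimensions sum to less than $\dim F$.
\item\label{i:point}
A point with stabilizer~$H$ contributes
$\overline{\tr_\gamma\alpha}\,\tr_\gamma\beta \big/
\big(|H|\det(1-\gamma)\big)$, with traces taken on derived fibers and
the determinant on the cotangent space.
\item\label{i:identity}
If $\dim X = 2k$ and both supports have dimension at most~$k$, then
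the identity sector contributes $(-1)^k$ times the intersection number
of the $k$-cycles of $\alpha$ and~$\beta$.
\end{enumerate}
\end{remark}

\subsection{Equivalences}

Every derived equivalence between projective orbifolds \cite{Kaw04},
or between smooth complete varieties \cite{Ola20}, has a
Fourier--Mukai kernel.  All orbifolds in the rest of this section are
of one of these two kinds.

\begin{prop}\label{p:rouquier}
Conjugation by an equivalence $D(Z') \to D(Z)$ is an isomorphism of
algebraic groups $\Aut^0(Z') \ltimes \Pic^0(Z') \to \Aut^0(Z) \ltimes
\Pic^0(Z)$.
\end{prop}
\begin{proof}
For smooth projective varieties this is Rouquier's theorem
\cite{Rou11}.  In general, the dg category of perfect complexes on~$Z$
is smooth and proper \cite{BLS16}.  Its autoequivalences therefore
form a group scheme locally of finite type
\cite[Corollary~3.24]{TV07}, which depends only on the dg category.
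The tangent space at the identity is the space $HH^1(Z)$ of
first-order deformations of the diagonal kernel.  Nonidentity sectors
have codimension at least~$2$ and contribute to Hochschild cohomology
only in degrees at least~$2$, so $HH^1(Z) = H^0(T_Z) \oplus
H^1(\OO_Z)$.  The connected subgroup $\Aut^0(Z) \ltimes \Pic^0(Z)$ has
this dimension, so it is the identity component.
\end{proof}

\begin{lemma}\label{l:support}
Let $E \in D(Z)$ and let $L$ be a line bundle with $E \otimes L \cong
E$.  If $f$ maps a smooth projective curve to the support of~$E$, then
$f^*L$ is torsion.
\end{lemma}
\begin{proof}
The ordinary pullback of some cohomology sheaf of~$E$ has rank $r >
0$.  Its torsion-free quotient is unchanged by tensoring with~$f^*L$.
Taking determinants shows that $f^*L^r$ is trivial.
\end{proof}

\section{Isometries from derived equivalences}\label{s:isometry}

The following setting is in force throughout this section.

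\begin{hyp}\label{h:bundle}
$X$ and~$X'$ are complete toric orbifolds, both projective or both
smooth, whose fans lie in the same lattice~$N$ and are preserved by an
involution~$g$ of~$N$.  The base $B$ is a product of $d \geq 1$ smooth
projective curves of distinct genera at least~$3$, none having a
nontrivial automorphism.  Finally, $\tB \to B$ is a connected \'etale
double cover whose involution is also called~$g$.  Set
$$
  Y = (X \times \tB)/g \qquad\text{and}\qquad Y' = (X' \times \tB)/g.
$$
\end{hyp}

\begin{remark}\label{r:bundle}
Any two points of a toric variety lie in a common affine open set
\cite{Wlo93}, so $Y$ and~$Y'$ have underlying varieties.  They are
projective or smooth when $X$ and~$X'$ are.  If the fans have the same
canonical function, then $Y$ and~$Y'$ are K-equivalent, because
discrepancies can be compared on the \'etale covers.  Note also that
$B$ has no nontrivial automorphism, since a morphism from a product of
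curves to a curve of genus at least~$2$ factors through a projection.
\end{remark}

Fix a point $q \in \tB$.  For either fiber, write $i$ for its
inclusion over~$q$ and $\pr$ for the projection to it from its product
with~$\tB$.

\begin{defn}\label{d:inert}
An object of $D(X \times \tB)$ is \emph{inert} if it is supported
over~$q$ and its isomorphism class is fixed by~$T$ and by tensoring
with some positive power of the canonical bundle.
\end{defn}

By Lemma~\ref{l:support}, the support of an inert object is a union of
K-trivial strata of~$X$.

\begin{thm}\label{t:isometry}
Under Hypothesis~\ref{h:bundle}, if $D(Y') \simeq D(Y)$ then there is
an equivalence $\Psi: D(X' \times \tB) \to D(X \times \tB)$ such that
\begin{enumerate}
\item
$\Psi$ and its inverse preserve inert objects, and
\item
the map $\psi = \pr_* \Psi i_*: K_0(X') \to K_0(X)$ preserves Euler
forms and commutes with~$g^*$ up to numerical equivalence.
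\end{enumerate}
\end{thm}
\begin{proof}
Let $Z$ be $Y$, $Y'$, or one of their double covers.  Then
$\Pic^0(Z)$ is the Picard variety of the base.  The group $\Aut^0(Z)$
acts trivially on the base, so it embeds in a finite product of
automorphism groups of fibers and is linear by \cite{Cox95}.  The
group in Proposition~\ref{p:rouquier} is thus the direct product of a
connected linear group and an abelian variety.  Conjugation by an
equivalence respects both factors.

Let $\Phi: D(Y') \to D(Y)$ be an equivalence with kernel~$\cK$.  The
first claim is that $\cK$ is supported on $Y' \times_B Y$.  Objects
supported at a point $y \in Y'$ are fixed by $\Pic^0(B)$, and hence so
are their images.  If a curve maps to the support of such an image,
then Lemma~\ref{l:support} shows that $\Pic^0(B)$ pulls back trivially
to the curve, so the curve is contracted in~$B$.  The images are
therefore supported over finite subsets of~$B$.  The category of
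objects supported at~$y$ has no orthogonal decomposition, because the
stabilizer of~$y$ acts faithfully on the tangent space.  Hence all of
the images lie over a single point $\sigma(y) \in B$.  The graph
of~$\sigma$ is the image of the support of~$\cK$, so it is closed, and
$\sigma$ is a morphism by Zariski's main theorem.  It is constant on
the fibers of $Y' \to B$, as these are rational, so it descends to a
morphism $B \to B$.  The kernel of~$\Phi^{-1}$ has the same support
as~$\cK$, so this morphism is invertible.  It is the identity by
Remark~\ref{r:bundle}, proving the claim.

Let $\pi$ and~$\pi'$ be the double covers of $Y$ and~$Y'$.  The
pullback of~$\cK$ along $\pi' \times \pi$ splits as $\cK_1 \oplus
\cK_g$, with summands supported over the diagonal of~$\tB$ and over
the graph of~$g$.  The involution of either factor exchanges the
summands.  The transform~$\Psi$ with kernel~$\cK_1$ therefore
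satisfies $g^*\Psi \cong \Psi g^*$ and $\pi_*\Psi \cong \Phi\pi'_*$ at
the level of kernels.  Construct $\Psi'$ from~$\Phi^{-1}$ in the same
way.  Then $\pi'_*\Psi'\Psi \cong \pi'_*$, and applying $\pi'^*$ gives
$$
  \Psi'\Psi \oplus g^*\Psi'\Psi \cong \mathrm{id} \oplus g^*.
$$
Comparing the summands supported over the diagonal of~$\tB$ yields
$\Psi'\Psi \cong \mathrm{id}$.  By symmetry, $\Psi$ is an equivalence.

The class of~$\cK_1$ is pushed forward from a class on $X' \times X
\times \tB$.  Restricting that class over $p \in \tB$ gives a
correspondence $\psi_p: K_0(X') \to K_0(X)$.  Base change gives $\Psi
i_* = i_*\psi_q$ and $i^*\Psi\pr^* = \psi_q$ on Grothendieck groups.
Thus $\psi = \psi_q$, and
$$
  \chi(\alpha,\beta)
  = \chi(\pr^*\alpha,\, i_*\beta)
  = \chi(\Psi\pr^*\alpha,\, i_*\psi\beta)
  = \chi(\psi\alpha, \psi\beta).
$$
Since $\tB$ is connected, $\psi_p$ is independent of~$p$ up to
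numerical equivalence.  The relation $g^*\Psi \cong \Psi g^*$ gives
$g^*\psi_q = \psi_{gq}\,g^*$, so item~2 holds.

Conjugation by~$\Psi$ takes the maximal torus $T \subseteq \Aut^0(X')$
to a maximal torus of $\Aut^0(X)$.  Compose $\Psi$ with an element of
$\Aut^0(X)$ to make this image~$T$.  Doing so does not change $\psi$
numerically.  Now $\Psi$ and its inverse preserve $T$-invariance and
support over~$q$, and they commute with Serre functors.  This proves
item~1.
\end{proof}

Here is the structure to be counted.

\begin{defn}\label{d:frame}
Classes $\alpha_1,\dots,\alpha_k \in K_0(X)$ form a \emph{frame} of
size~$k$ if
$$
  \chi(\alpha_r - g^*\alpha_r,\ \alpha_s - g^*\alpha_s) = 4\delta_{rs}
  \quad\text{for all } r \text{ and } s.
$$
The frame is \emph{supported} on a $g$-stable closed set if every
$\alpha_r$ is the class of a complex supported there.
\end{defn}

The map~$\psi$ in Theorem~\ref{t:isometry} takes frames to frames.

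\section{A pair of projective toric orbifolds}\label{s:projective}

\subsection{The fans}

Apply Section~\ref{sub:gale} to nine labels, whose weights are the
columns below.
$$
\begin{array}{c|rrrrrrrrr}
  & a_1 & a_2 & b_1 & b_2 & e_1 & h_1 & h_0 & h_2 & e_2\\ \hline
x &  1  &  0  & -2  & -4  &  4  &  1  &  1  &  0  & -1\\
y &  0  &  1  & -4  & -2  & -1  &  0  &  1  &  1  &  4\\
z &  1  &  1  & -1  & -1  &  0  &  0  &  0  &  0  &  0
\end{array}
$$
The lattice~$N$ has rank~$6$.  Exchanging the subscripts $1$ and~$2$
exchanges the first two rows, so it defines an involution~$g$ of~$N$.
The last five labels are \emph{horizontal}.  They lie in the
half-plane $x+y > 0$ and are listed counterclockwise.  In the plane $z
= 0$,
\begin{equation}\label{e:sums}
\begin{aligned}
  -(a_1+b_1) &= (1,4), &\qquad -(a_2+b_1) &= (2,3),\\
  -(a_1+b_2) &= (3,2), &\qquad -(a_2+b_2) &= (4,1).
\end{aligned}
\end{equation}
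None of these is a multiple of a horizontal weight, and all satisfy
$x+y > 0$.  Every positive relation among the weights therefore has at
least four terms.  Hence each facet of~$\Gamma$ contains exactly five
of the nine vectors and is simplicial.

Take the $g$-invariant points $\theta = (\frac56,\frac56,1)$ and
$\theta' = (-\frac73,-\frac73,-1)$.  Both $\theta - a_1$ and $\theta' -
b_1$ are positive multiples of $(-1,5,0)$, which lies strictly between
$h_2$ and~$e_2$.  Comparing this direction with the horizontal weights
and with~\eqref{e:sums} shows that both points are generic and gives
the following complete list of triples up to the action of~$g$.
Orders of stabilizers are in parentheses.
$$
\begin{array}{c|lll|l}
 & \multicolumn{3}{c|}{\text{inner}} & \text{outer}\\ \hline
\theta
 & a_1e_2h_0\ (5) & a_1e_2h_1\ (4) & a_1e_2h_2\ (1) & a_1e_1e_2\\
 & a_1a_2h_0\ (2) & a_1a_2h_2\ (1) &                & a_1b_1h_2\\
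 & a_1b_2h_0\ (1) & a_1b_2h_2\ (3) &                & \\ \hline
\theta'
 & b_1e_2h_0\ (5) & b_1e_2h_1\ (4) & b_1e_2h_2\ (1) & b_1e_1e_2\\
 & b_1b_2h_0\ (4) & b_1b_2h_2\ (2) & a_2b_1h_2\ (2) & a_1b_1h_2
\end{array}
$$
The outer triples $a_1b_1h_2$ and $a_2b_2h_1$ give cones $\sigma_1$
and~$\sigma_2$ common to the two subdivisions.  The other outer
triples give the two triangulations of the cone~$H$ spanned by
$a_1,a_2,b_1,b_2,h_0,h_1,h_2$, whose only relation in~$N$ is $a_1+a_2
= b_1+b_2$.  The inner cones therefore have the same union for
$\theta$ as for~$\theta'$.  Let $U$ and~$U'$ be the toric orbifolds
defined by the inner cones.  Their canonical bundles are trivial.

\begin{prop}\label{p:compactify}
There are projective toric orbifolds $X \supseteq U$ and $X' \supseteq
U'$ whose fans are $g$-invariant and have the same canonical function,
such that
\begin{enumerate}
\item\label{i:gorenstein}
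the inner cones are the only Gorenstein maximal cones, and
\item\label{i:trapped}
every K-trivial stratum meeting $U$ or~$U'$ is contained in it.
\end{enumerate}
\end{prop}
\begin{proof}
Perform the same operations on both subdivisions.  Star subdivide at a
$g$-invariant vector $\nu_0$ relatively interior to the cone on
$h_0,h_1,h_2$.  Star subdivide at a vector $\nu_1$ interior
to~$\sigma_1$, and at $g\nu_1$.  Then complete the fan by joining its
boundary to a $g$-invariant vector~$\nu_2$ interior to~$-\Gamma$.  No
inner cone is affected, since every inner triple contains some~$h_j$.
Each operation preserves the existence of a strictly convex support
function; for the last one, give $\nu_2$ a sufficiently large value.

Because the facets of~$\Gamma$ are simplicial, the two complete fans
agree away from $H$ and the inner cones.  On the inner cones both
canonical functions equal~$\kappa$.  On~$H$, the relation $a_1+a_2 =
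b_1+b_2$ makes both of them linear on each of the three cones spanned
by $a_1,a_2,b_1,b_2,\nu_0$ and two of the~$h_j$.  Hence the canonical
functions coincide.

For item~\ref{i:gorenstein}, choose the new vectors in order, each one
primitive.  Each new vector~$\nu$ ranges over an open cone in a
rational subspace of dimension at least~$2$.  Confine it to a narrow
closed subcone with nonempty interior.  For any maximal cone created
by~$\nu$, the integral functionals equal to~$1$ on the other five
generators form either the empty set or a coset $m + \ZZ f$, where $f$
does not vanish at nonzero points of the subcone.  The new cone is
Gorenstein only if $(m+cf)(\nu) = 1$ for some integer~$c$, and $c$ is
bounded as $\nu$ varies in the subcone.  So it suffices to avoid
finitely many proper affine subspaces.  This is possible because
primitive vectors have positive density.

If item~\ref{i:trapped} failed, some K-trivial invariant curve would
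join an inner fixed point to a fixed point that is not inner.  The
canonical function would equal~$\kappa$ on both maximal cones,
contradicting item~\ref{i:gorenstein}.
\end{proof}

\subsection{Frames on $X'$}

\begin{prop}\label{p:two}
$X'$ has a frame of size~$2$ consisting of line bundles on complete
strata contained in~$U'$.
\end{prop}
\begin{proof}
The strata $S = b_1b_2e_1h_1h_2$ and $P = b_1b_2h_0h_1h_2$ are
complete surfaces in~$U'$.  It suffices to show that the sheaves
$$
  \OO_S, \quad \OO_{gS}, \quad \OO_P(D_{h_1}), \quad \OO_P(D_{h_2}),
$$
which $g$ exchanges in pairs, are mutually orthogonal of norm~$2$.
The identity sector contributes nothing, by
Remark~\ref{r:RR}.\ref{i:zero}.  Up to~$g$, the fixed points on these
surfaces with nontrivial stabilizer are $b_2e_1h_2$, $b_1b_2h_2$, and
$b_1b_2h_0$.  They lie on the following nonidentity sectors.
\begin{itemize}
\item
The elements of order~$4$ at $b_2e_1h_2$ fix the curve $a_2b_2e_1h_2$.
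It meets each of the surfaces in at most a point, so it
contributes~$0$.

\item
The elements of order~$2$ at $b_2e_1h_2$ and $b_1b_2h_2$ both act on a
weight by $(-1)^x$.  They fix the surface $F = a_2b_1b_2e_1h_2$.  This
meets $gS$ and~$P$ in a point and meets $S$ in the curve $C =
b_1b_2e_1h_2$, so it contributes only to $\chi(\OO_S,\OO_S)$.  The
Koszul complex shows that $\ch_\gamma\OO_S$ has leading term $2^3[C]$,
and the denominator in Theorem~\ref{t:RR} has leading term~$2^4$.  The
contribution is thus $-4\,C^2$, with $C^2$ computed on~$F$.  Modulo
$b_2$ and~$h_2$, the weights of $b_1,e_1,a_2$ are $2,4,-4$.  So $C$ is
the weighted projective stack $\PP(2,4)$, with normal bundle
$\OO(-4)$.  Hence $C^2 = -\frac12$, and the contribution is~$2$.

\item
At $b_1b_2h_0$ the character group is $\ZZ/4$, via $x-y+2z$.  Each of
the pairs $h_1,h_2$ and $e_1,e_2$ and $a_2,a_1$ has weights $1,-1$.
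The three sectors are points lying only on~$P$.  They contribute
$$
  \frac14 \sum_{\zeta^4 = 1} \zeta^{2(j-k)}\,|1-\zeta|^2 = 2\delta_{jk}
$$
to $\chi\big(\OO_P(D_{h_j}),\OO_P(D_{h_k})\big)$ for $j,k \in
\{1,2\}$.\qedhere
\end{itemize}
\end{proof}

\subsection{Frames on $X$}

\begin{lemma}\label{l:strata}
The complete strata of dimension at least~$3$ in~$U$ are the
threefolds
$$
  V_1 = a_1a_2e_2h_0h_1h_2, \quad W_1 = a_1a_2b_2e_2h_0h_2, \quad
  V_2 = gV_1, \quad W_2 = gW_1.
$$
\end{lemma}
\begin{proof}
These four strata are complete and contain only inner triples.
Conversely, let $J$ name such a stratum, so $|J| \geq 6$.  It contains
some~$a_j$, so it cannot contain both $e_1$ and~$e_2$.  If it contains
neither $b_1$ nor~$b_2$, then it is $V_1$ or~$V_2$.  If $b_2 \in J$,
then completeness and~\eqref{e:sums} prevent $J$ from meeting both
$\{e_1,h_1\}$ and $\{h_0,h_2,e_2\}$.  If $b_1 \in J$, then likewise
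$J$ cannot meet both $\{e_1,h_1,h_0\}$ and $\{h_2,e_2\}$.  So if $J$
contains exactly one~$b_j$, it is $W_1$ or~$W_2$.  If it contains
both, then up to~$g$ it is $a_1a_2b_1b_2e_2h_2$, which contains the
outer triple $a_1b_1h_2$.
\end{proof}

\begin{lemma}\label{l:long}
If $Z = m(V_1-V_2) + n(W_1-W_2)$ for integers $m$ and~$n$, not both
zero, then $-Z^2 \geq \frac{20}3$.
\end{lemma}
\begin{proof}
The divisor $D_{a_1}$ misses $V_1$ and~$W_1$.  Reducing weights
modulo~$a_1$ therefore expresses the restrictions of the divisor
classes to these strata as linear forms in two classes $s$ and~$t$:
\begin{gather*}
  h_1 = s, \quad h_2 = t, \quad h_0 = s+t, \quad
  e_1 = 4s-t, \quad e_2 = 4t-s,\\
  a_2 = t-s, \quad b_1 = -s-4t, \quad b_2 = -3s-2t.
\end{gather*}
The rational cohomology of~$V_1$ has relations $a_2e_2 = h_0h_1h_2 =
0$, and $a_2h_0h_1$ is the class of a point with trivial stabilizer.
For~$W_1$ the relations are $h_0h_2 = a_2b_2e_2 = 0$, and the point
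class is $a_2b_2h_0$.  These conditions determine the integral of any
cubic form $f(s,t)$:
$$
  \int_{V_1} f = \frac{f(1,1)}6 - \frac{f(4,1)}{60}, \qquad
  \int_{W_1} f = \frac{f(1,0)}3 - \frac{f(1,-1)}{10}.
$$
The classes of $V_1,V_2,W_1,W_2$ are $b_1b_2e_1$, $b_1b_2e_2$,
$b_1e_1h_1$, $b_2e_2h_2$.  Substituting them gives the intersection
numbers
$$
\begin{array}{c|cccc}
    &  V_1  &  V_2 &  W_1  &  W_2\\ \hline
V_1 & -31/2 & 25/2 &  11/2 & -5/2\\
W_1 &  11/2 & -5/2 & -17/6 &  1/2
\end{array}
$$
and the rest follow by applying~$g$.  Hence
$$
  -Z^2 = 56m^2 - 32mn + \tfrac{20}3 n^2
       = \tfrac4{15}\big((5n-12m)^2 + 66m^2\big) \geq \tfrac{20}3.
$$
\end{proof}

\begin{prop}\label{p:one}
No frame of size~$2$ on~$X$ is supported on the union of the complete
strata contained in~$U$.
\end{prop}
\begin{proof}
Work in the Grothendieck group of coherent sheaves on that union, and
let $\xi = \alpha - g^*\alpha$.  The four threefolds in
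Lemma~\ref{l:strata} have trivial generic stabilizer, so the $3$-cycle
$Z$ of~$\xi$ has the form $m(V_1-V_2) + n(W_1-W_2)$ with $m,n \in
\ZZ$.  The identity sector contributes $-Z^2$ to $\chi(\xi,\xi)$.  Up
to~$g$, the other sectors meeting~$U$ are as follows.
\begin{itemize}
\item
At $a_1e_2h_0$, every nonidentity element fixes only the direction
$e_1$.  At $a_1e_2h_1$, the elements of order~$4$ fix only~$b_1$, and
the element of order~$2$ fixes only $b_1$ and~$b_2$.  Neither
$a_1e_1e_2h_0$ nor $a_1b_1b_2e_2h_1$ contains a second inner triple.
So these sectors have positive dimension and are affine within~$U$.
They meet the support of~$\xi$ in finite sets and contribute~$0$.

\item
The point $a_1a_2h_0$ has type $\frac12(1,1,1,1,1,1)$.  It is fixed
by~$g$, so $\xi$ has trace~$0$ there.

\item
The point $p = a_1b_2h_2$ has type $\frac13(1,1,1,2,2,2)$.  Both of
its sectors are points with $\det(1-\gamma) = 27$, so their
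contributions to $\chi(\xi,\xi)$ are nonnegative.
\end{itemize}

If $\chi(\xi,\xi) = 4$, then Lemma~\ref{l:long} therefore forces $Z =
0$.  Each orbit is a torus times the classifying stack of a finite
abelian group, whose characters extend to line bundles on~$X$.  By the
localization sequence, $\xi$ is thus an integer combination of line
bundles on strata of codimension at least~$4$.  Fix a generator
$\gamma$ of the stabilizer of~$p$, and let $\zeta$ be a primitive cube
root of unity.  Koszul complexes show that
$$
  \tr_\gamma\xi \in (1-\zeta)^4\,\ZZ[\zeta] = 9\,\ZZ[\zeta].
$$
Let $\xi$ and~$\eta$ be two such classes of norm~$4$, with traces
$9\lambda$ and~$9\mu$.  By Remark~\ref{r:RR}.\ref{i:point}, the points
$p$ and~$gp$ each contribute $\bar\lambda\mu + \lambda\bar\mu$ to
their pairing, so
$$
  \chi(\xi,\eta) = 4\,\mathrm{Re}(\bar\lambda\mu).
$$
In particular $|\lambda| = |\mu| = 1$.  Then $\bar\lambda\mu$ is a
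sixth root of unity, and its real part is not zero.
\end{proof}

\begin{remark}\label{r:wall}
The factorization into flops in \cite[\S3]{Kaw16} rests on the
assertion that a wall of one fan that is absent from the other
corresponds to a K-trivial curve.  This can fail when the wall lies in
a hyperplane along which the canonical function bends.  Here the wall
spanned by $a_2,b_1,b_2,h_0,h_1$ is absent from the fan of~$X'$,
because every $\theta'$-triple contains $b_1$ or~$b_2$.  Its curve
leaves~$U$, so it is not K-trivial, by
Proposition~\ref{p:compactify}.\ref{i:trapped}.  No claim is made
about whether $D(X) \simeq D(X')$ when the involution is ignored.
\end{remark}

\section{A pair of smooth complete toric fourfolds}\label{s:smooth}

\subsection{The fans}

Identify $\ZZ^3$ with the points at height~$1$ in $N = \ZZ^4$.  Let
$r(x,y,z) = (-y,x,z)$ and $g = r^2$.  Set
\begin{gather*}
  w = (0,0,0), \qquad w' = (0,0,1),\\
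  u_0 = (1,1,2), \qquad u_1 = (0,1,2), \qquad v_0 = (1,0,-1),
\end{gather*}
with $u_{j+2} = ru_j$ and $v_{j+1} = rv_j$.  The oriented triangles
\begin{gather*}
  \tau_1 = v_0u_1u_0, \qquad \tau_2 = v_0u_2u_1, \qquad
  \tau_3 = v_0v_1u_2,\\
  w'u_0u_1, \qquad w'u_1u_2, \qquad wv_1v_0
\end{gather*}
and their rotations form a combinatorial sphere, namely an annulus
with two caps.  Their determinants as seen from $(0,0,s)$ are
\begin{equation}\label{e:det}
  1+s, \quad 1+s, \quad 2-s, \quad 1-s, \quad 1-s, \quad s.
\end{equation}
These are positive at $o = (0,0,\frac12)$.  The upward ray from~$o$
meets the sphere only at~$w'$, around which the cap winds once.
Radial projection from~$o$ thus has degree~$1$, so the sphere bounds a
polyhedron~$R$ that is star-shaped about~$o$.

Join $w$ to every triangle not containing it.  By~\eqref{e:det} the
resulting tetrahedra are positively oriented.  They form a
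combinatorial ball with embedded boundary~$\partial R$, so by degree
they triangulate~$R$.  The same holds for~$w'$.  The tetrahedra that
are not unimodular are the rotations of $w\tau_3$ in the first
triangulation and of $w'\tau_1$ and $w'\tau_2$ in the second.

To remove them, let $y_1 = (1,1,1)$, $y_2 = (0,1,1)$, and $y_3 =
(0,1,0)$.  The vertices of $\tau_1,\tau_2,\tau_3$ sum in~$N$ to
\begin{equation}\label{e:flip}
  2y_1 + w', \qquad 2y_2 + w', \qquad 2y_3 + w,
\end{equation}
respectively.  With $o$ as origin, $y_k$ is a combination of the
vertices of~$\tau_k$ with coefficients $\frac23,\frac23,\frac13$ in
some order.  It therefore lies beyond~$\tau_k$ and interior to the
cone over it.  Attaching the unimodular tetrahedra $y_k\tau_k$ and
their rotations gives a polyhedron $R^+$, again star-shaped about~$o$.

Extend both triangulations to~$R^+$.  In the first, use~\eqref{e:flip}
to replace $w\tau_3$ and $y_3\tau_3$ by three unimodular tetrahedra
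around the edge $wy_3$.  In the second, do the same around $w'y_1$
and~$w'y_2$.  Repeat for all rotations.  The results are unimodular
triangulations $\cT$ and~$\cT'$ of~$R^+$ that agree on its boundary.
Let $U$ and~$U'$ be the smooth toric fourfolds given by the cones over
them.

\begin{prop}\label{p:complete}
There are smooth complete toric varieties $X \supseteq U$ and $X'
\supseteq U'$ whose fans are $g$-invariant and have the same canonical
function, such that every K-trivial stratum of~$X$ of dimension at
least~$2$ lies in~$U$.
\end{prop}
\begin{proof}
Complete both fans by joining $\partial R^+$ to the ray through
$-(o,1)$.  The new cones are the same for both, and they include all
singular cones.  Functorial resolution \cite[Chapter~3]{Kol07}
commutes with open immersions and group actions and leaves the smooth
locus unchanged.  So it subdivides the new cones $g$-invariantly, in
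the same way for both fans, without altering $U$ or~$U'$.  Then blow
up every fixed point outside $U$ and~$U'$.  The canonical functions
equal the height on the cone over~$R^+$, and the fans agree elsewhere.
A stratum of dimension at least~$2$ not contained in~$U$ contains a
line in one of the last exceptional divisors, on which $K_X$ has
degree~$-3$.
\end{proof}

\subsection{Frames}

\begin{prop}\label{p:four}
$X'$ has a frame of size~$4$ consisting of structure sheaves of
complete strata contained in~$U'$.
\end{prop}
\begin{proof}
By~\eqref{e:flip}, each of the eight rotations of the edges $w'y_1$
and~$w'y_2$ gives a plane $\PP^2$ with normal bundle $\OO(-1) \oplus
\OO(-2)$.  These planes are disjoint and have self-intersection~$2$,
and $g$ exchanges them in pairs.  Choose one from each pair and apply
Remark~\ref{r:RR}.\ref{i:identity}.
\end{proof}

\begin{prop}\label{p:three}
No frame of size~$3$ on~$X$ is supported on the union of the K-trivial
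strata.
\end{prop}
\begin{proof}
The triangulation~$\cT$ has no interior vertex.  Its interior edges
are $ww'$, the eight edges~$wu_j$, and the four rotations of~$wy_3$.
The surface for $ww'$ is $g$-invariant.  Write $S_j$ for the surface
of~$wu_j$ and $P_2$ for that of~$wy_3$, with $P_{j+2} = rP_j$.  By
Proposition~\ref{p:complete}, if $\alpha$ is supported on K-trivial
strata then $\alpha - g^*\alpha$ has $2$-cycle
$$
  Z = \sum_{j \in \ZZ/8} m_jS_j + \sum_{j \text{ even}} n_jP_j,
  \qquad m_{j+4} = -m_j, \quad n_{j+4} = -n_j,
$$
and Euler pairings of such classes are intersection numbers of their
cycles.

The surfaces of distinct edges $wa$ and~$wb$ are disjoint unless $wab$
is a triangle.  If that triangle is interior, their intersection
number is the degree of~$D_w$ on its curve, which is the coefficient
of~$w$ in the wall relation.  The relations needed are
$$
\begin{array}{ll}
  wu_0u_1: & v_0 + w' + u_1 - u_0 - 2w = 0,\\
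  wu_1u_2: & v_0 + w' + u_2 - u_1 - 2w = 0,\\
  wu_2y_3: & v_0 + v_1 + u_2 - 2y_3 - w = 0,\\
  wu_2v_1: & y_3 + u_3 - u_2 - w = 0.
\end{array}
$$
Thus $S_jS_{j+1} = -2$, while $S_jP_j = -1$ and $P_j^2 = 2$ for
even~$j$.  For $S_j^2$, multiply the principal divisor of the second
coordinate function by $D_w \cdot S_j$.  That function is $0$ at~$w$
and $1$ at $u_1$ and~$u_2$.  On the link $w',u_0,v_0,u_2$ of~$wu_1$
its values are $0,1,0,1$, so $S_1^2 = 2+2 = 4$.  On the link
$w',u_1,v_0,y_3,v_1,u_3$ of~$wu_2$ they are $0,1,0,1,1,0$, so $S_2^2 =
2+1+1 = 4$.  Consequently
$$
  \tfrac14 Z^2 = \sum_{j=0}^3 (m_j - m_{j+1})^2
               + n_0(n_0 - m_0) + n_2(n_2 - m_2).
$$

Let $\mu = \max_j |m_j|$.  The sequence $m_j$ changes by $2\mu$ over
some four consecutive steps, so the sum of squares is at least
$\max(2\mu,\mu^2)$.  Each of the last two terms is at least $-\lfloor
\mu^2/4 \rfloor$.  Hence $\frac14 Z^2 \geq 2$ whenever $\mu \geq 1$.
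The only cycles with $Z^2 = 4$ are therefore $\pm(P_0-P_4)$ and
$\pm(P_2-P_6)$, and no three of these are mutually orthogonal.
\end{proof}

\begin{remark}\label{r:nonprojective}
The fourfold~$X$ is not projective.  The walls $wv_0u_1$ and $wv_0u_2$
have relations $u_0 + u_2 - 2u_1 = 0$ and $u_1 + y_3 - 2v_0 - 2u_2 +
2w = 0$.  Adding these to the last two relations in the preceding
proof, and summing over rotations, makes every coefficient vanish.
The corresponding sixteen curves thus have numerically trivial sum.
\end{remark}

\section{Counterexamples from frames}\label{s:counterexamples}

\begin{cor}[{counterexample to \cite[Conjecture~2.2]{Kaw05}}]\label{c:projective}
For every $n \geq 7$ there are K-equivalent projective varieties of
dimension~$n$, with only abelian quotient singularities, whose
associated smooth Deligne--Mumford stacks have inequivalent bounded
derived categories of coherent sheaves.
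\end{cor}
\begin{proof}
Take $X$ and~$X'$ from Proposition~\ref{p:compactify}, and form $Y$
and~$Y'$ as in Hypothesis~\ref{h:bundle} with $d = n-6$.  They are
projective and K-equivalent by Remark~\ref{r:bundle}.  Suppose that
they are derived equivalent, and let $\Psi$ be as in
Theorem~\ref{t:isometry}.  If $E$ is a member of the frame in
Proposition~\ref{p:two}, then $i_*E$ is inert.  Hence $\Psi i_*E$ is
supported on a union of K-trivial strata of~$X$.

This support lies in~$U$.  Otherwise it contains a fixed point outside
of~$U$, and some simple sheaf~$Q$ at that point has $\Hom^*(\Psi i_*E,
Q) \neq 0$.  The sheaf~$Q$ is inert, but $Q \otimes \omega \not\cong
Q$ by Proposition~\ref{p:compactify}.\ref{i:gorenstein}.  The object
$\Psi^{-1}Q$ is inert and indecomposable.  Its support is thus a
connected union of K-trivial strata, and it meets the support of~$E$.
By Proposition~\ref{p:compactify}.\ref{i:trapped} it lies in~$U'$.
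The canonical bundle is trivial on a neighborhood of $U' \times
\{q\}$, so $\Psi^{-1}Q \otimes \omega \cong \Psi^{-1}Q$.  This is
impossible, because $\Psi$ commutes with Serre functors.

Therefore $\psi$ carries the frame in Proposition~\ref{p:two} to a
frame of size~$2$ supported on complete strata in~$U$, contradicting
Proposition~\ref{p:one}.
\end{proof}

\begin{cor}\label{c:smooth}
For every $n \geq 5$ there are K-equivalent smooth complete varieties
of dimension~$n$ with inequivalent bounded derived categories of
coherent sheaves.
\end{cor}
\begin{proof}
Take $X$ and~$X'$ from Proposition~\ref{p:complete}, and form $Y$
and~$Y'$ with $d = n-4$.  They are smooth, complete, and K-equivalent
by Remark~\ref{r:bundle}.  The sheaves in Proposition~\ref{p:four}
push forward under~$i$ to inert objects.  If $D(Y') \simeq D(Y)$, then
Theorem~\ref{t:isometry} carries them to a frame of size~$4$ supported
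on the K-trivial strata of~$X$, contradicting
Proposition~\ref{p:three}.
\end{proof}

\begin{remark}\label{r:open}
The varieties in Corollary~\ref{c:projective} are singular, and the
variety~$Y$ in Corollary~\ref{c:smooth} is not projective, by
Remark~\ref{r:nonprojective}.  Theorem~\ref{t:isometry} applies
equally to smooth projective fibers, but no such pair with different
frame counts is constructed here.
\end{remark}

\end{document}
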